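# A $p$-adic Simpson correspondence for all morphisms of proper rigid spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a complete algebraically closed extension of $\mathbb Q_p$. We show that the $p$-adic Simpson correspondences of all proper rigid spaces over $C$ can be chosen simultaneously, in such a way that they commute with pullback along every morphism. No twisted pullback is needed.

Second, we show that this correspondence turns higher direct images of arbitrary $v$-vector bundles into relative Dolbeault cohomology, over the locus where the morphism is smooth. There is no smallness assumption.

## 1. Introduction

Many applications of complex non-abelian Hodge theory rest on its compatibility with pullbacks and direct images. The $p$-adic theory depends on choices that obstruct this compatibility.

The problem appears already in rank one. Let $X$ be a smooth proper rigid space over $C$. Heuer [H1] shows that its $v$-Picard functor is an extension

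$$0\to \mathbf{Pic}_{X,\text{ét}}\to \mathbf{Pic}_{X,v}\to H^0(X,\Omega_X)\otimes\mathbb G_a\to 0. \tag{1}$$

The $p$-adic Simpson correspondence splits (1) on $C$-points. The splitting depends on an exponential for $C$ and on a lift of $X$ to $B_{\mathrm{dR}}^+/\xi^2$, and a morphism $X\to Y$ need not respect the chosen lifts. The following is known.

1. Faltings [Fa] constructed the correspondence for curves. For morphisms that do not lift, he introduced a twisted pullback of Higgs bundles.
2. Heuer [H2] constructed it for smooth proper rigid spaces and compared cohomology. His equivalence is natural in the pair consisting of $X$ and its lift.
3. Cai–Liu [CL] extended it to singular proper spaces. Their equivalence is natural for morphisms of lifted hypercovers.
4. Abbes–Gros [AG] and Abbes–Gros–Tsuji [AGT2] treat proper log smooth direct images of *small* objects. When the morphism does not lift, this requires twisted direct images.
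5. Bhatt–Zhang obtain a correspondence without choices, in which Higgs bundles are replaced by sheaves twisted by a gerbe on the cotangent bundle; see [Bh, §4].

### 1.1. Pullback along arbitrary morphisms

Our first result is that one can have both untwisted Higgs bundles and untwisted pullbacks. For singular $X$, a Higgs bundle means a compatible family of Higgs bundles on the smooth proper spaces mapping to $X$.

**Theorem 1.1.** *There are exact tensor equivalences*

$$\mathrm S_X:\mathrm{Higgs}(X)\xrightarrow{\ \sim\ }\mathrm{Vect}(X_v),$$

*one for each proper rigid space $X$ over $C$, and tensor isomorphisms $f^*\mathrm S_Y\cong \mathrm S_Xf^*$, one for each morphism $f:X\to Y$, which are compatible with composition.*

**Corollary 1.2.**

1. *If any abstract group acts on a proper rigid space, then equivariant $v$-vector bundles are equivalent to equivariant Higgs bundles. The same holds for every small diagram of proper rigid spaces.*
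2. *On $C$-points, the sequence (1) has a splitting that is natural for all morphisms of smooth proper rigid spaces.*

For algebraic varieties, compatible lifts can be obtained by base change along a discontinuous ring section $C\to B_{\mathrm{dR}}^+/\xi^2$. Such a base change is not available for analytic spaces.

### 1.2. Higher direct images

Let $f:X\to Y$ be any morphism of smooth proper rigid spaces, and let $W\subseteq Y$ be a Zariski-open subspace over which $f$ is smooth. The relative Dolbeault cohomology of a Higgs bundle on $X$ is a Higgs sheaf on $W$. Its Higgs field may have poles along $Y\setminus W$, so the correspondences above do not apply to it. We use the naturality behind Theorem 1.1 to extend $\mathrm S_Y$ to a functor $\mathrm S_W$ on such sheaves.

**Theorem 1.3.** *For every Higgs bundle $E$ on $X$ and every $i\geq 0$, there is a natural isomorphism*

$$\mathrm S_W\big(R^if_*(E\otimes\Omega^\bullet_{X/Y})|_W\big)\xrightarrow{\ \sim\ }R^if_{\text{proét}*}\,\mathrm S_X(E)|_W .$$

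By Theorem 1.1, this computes the higher direct images over $W$ of every $v$-vector bundle on $X$. For $Y$ a point, it recovers a cohomological comparison as in [H2]. For local systems it gives the following.

**Corollary 1.4.** *Let $\mathbb L$ be a $\mathbb Z_p$-local system on $X$, and let $E$ be the Higgs bundle with $\mathrm S_X(E)=\mathbb L\otimes\widehat{\mathcal O}$. Then, over $W$,*

$$(R^if_*\mathbb L)\otimes\widehat{\mathcal O}\cong \mathrm S_W\big(R^if_*(E\otimes\Omega^\bullet_{X/Y})\big).$$

### 1.3. Scope and sources of the method

For an individual space, the equivalence is due to Heuer and Cai–Liu. The new assertions are the simultaneous naturality and Theorem 1.3. The compatible system is obtained non-constructively and is not canonical. We do not settle the representability of the Picard functor discussed in [H1], or Faltings' question of which Higgs bundles come from representations.

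Twisting by invertible modules on spectral varieties is Heuer's method [H2]. The torsors in §3 are versions of the Higgs–Tate torsors of [AGT1]. Spreading out is due to Conrad–Gabber [BMS, §13], and is used to produce lifts in [Gu] and [CL]. Combining an exponential with the Primitive Comparison Theorem goes back to the abelian theory; see [Ge]. A short proof of the splitting property of the gerbe, due to Petrov, is in [Bh, Theorem 4.3.2].

### Notation

Rigid spaces are adic spaces locally of finite type over $C$, unless another field is named. We fix a compatible system of $p$-power roots of unity and omit Tate twists. We also fix an exponential, that is, a continuous homomorphism $\mathrm{Exp}:C\to 1+\mathfrak m_C$ splitting the logarithm.

We write $X_{\text{proét}}$ for the site of [S1], $\widehat{\mathcal O}$ for its completed structure sheaf, and $\nu:X_{\text{proét}}\to X_{\text{ét}}$ for the projection. Thus $\nu^*$ takes $\mathcal O_X$-modules to $\widehat{\mathcal O}$-modules. Vector bundles on $X_{\text{proét}}$ and on $X_v$ agree [KL2, Theorem 3.5.8]. On $X_v$ we write $\mathcal O$ for the structure sheaf and $\mathcal O_1^\times=1+\mathfrak m_C\mathcal O^+$.

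We use resolution of singularities for rigid spaces [Te], and the fact that proper surjections are $v$-covers [S3, Lemma 12.11].

## 2. The Simpson functors

In this section we state a more precise form of the results and outline the proof.

### 2.1. Higgs sheaves

For smooth $X$, put $\mathcal S_X=\operatorname{Sym}T_X$. A *Higgs sheaf* is an $\mathcal S_X$-module on $X_{\text{ét}}$. It is *coherent*, or a *Higgs bundle*, if the underlying $\mathcal O_X$-module is coherent, or finite locally free. For any proper $X$ we set

$$\mathrm{Higgs}(X)=\varprojlim_{Y\to X}\mathrm{Higgs}(Y),$$

the 2-limit of the categories of Higgs bundles over all smooth proper $Y$ mapping to $X$. For smooth $X$ this is the usual category. Exactness is tested on each $Y$.

Now let $Y$ be smooth and proper, let $W\subseteq Y$ be Zariski-open, and let $\mathcal I$ be the ideal of $Y\setminus W$. Let $B$ be a quotient algebra of $\mathcal S_W$ that is coherent over $\mathcal O_W$. It defines a closed subspace $Z\subseteq T^*W$, finite over $W$.

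**Definition 2.1.** A *probe* for $B$ consists of a smooth proper space $P$, a morphism $g:P\to Y$ with $P^\circ=g^{-1}(W)$ Zariski-dense, and a section $\xi$ of $g^*\Omega_Y$ over $P^\circ$, such that:

1. $\xi$ maps $P^\circ$ into $Z$;
2. $\xi$ is meromorphic, that is, $\mathcal I^m\xi$ extends to $P$ for some $m$;
3. the image of $\xi$ in $\Omega_P$ extends to a holomorphic form $\eta$ on $P$.

We say that $B$ is *of the first kind* if $P^\circ\to Z$ is surjective for some probe. A Higgs sheaf is *of the first kind* if it is a coherent module over such a $B$.

Every coherent Higgs sheaf on $Y$ restricts to one of the first kind on $W$: resolve the components of its spectral variety that meet the preimage of $W$. Higgs bundles on $W$ with nilpotent field are also of the first kind.

**Definition 2.2.** Let $f:X\to W$ be a smooth proper morphism of smooth rigid spaces. Let $J\subseteq\mathcal S_X$ be the ideal generated by $T_{X/W}$, so that $\mathcal S_X/J=f^*\mathcal S_W$. For a Higgs sheaf $N$ on $X$, set

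$$H^i_f(N)=R^if_*\,R\mathcal Hom_{\mathcal S_X}(\mathcal S_X/J,N).$$

This is a Higgs sheaf on $W$. By the Koszul resolution, its underlying $\mathcal O_W$-module is $R^if_*(N\otimes\Omega^\bullet_{X/W})$. If $N$ is coherent, so is $H^i_f(N)$, by Kiehl's theorem.

### 2.2. The Main Theorem

**Theorem 2.3.** *For every Zariski-open subspace $W$ of a smooth proper rigid space $Y$, there is an exact faithful functor $\mathrm S_W$ from Higgs sheaves of the first kind to $\widehat{\mathcal O}$-modules on $W_{\text{proét}}$. These functors are compatible with restriction from $Y$ to $W$, and have the following properties.*

1. *$\mathrm S_Y$ is a tensor functor and induces an equivalence $\mathrm{Higgs}(Y)\cong\mathrm{Vect}(Y_v)$.*
2. *For all morphisms $f:X\to Y$ of smooth proper spaces there are tensor isomorphisms $f^*\mathrm S_Y\cong\mathrm S_Xf^*$, compatible with composition.*
3. *For vector bundles, parts 1 and 2 extend to all proper rigid spaces.*
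4. *Suppose that $f:X\to Y$ as in part 2 is smooth over $W$. If $N$ is of the first kind on $X_W$, then $H^i_f(N)$ is of the first kind, and naturally*

$$\mathrm S_W(H^i_f(N))\cong R^if_{\text{proét}*}\,\mathrm S_{X_W}(N).$$

### 2.3. Outline of proof strategy

A lift of $X$ enters the correspondence only through a torsor under $\nu^*T_X$. The proof has three steps.

(A) These torsors can be chosen compatibly with all morphisms (§3). For finitely many morphisms we use spreading out. Properness then makes the full problem a system of linear equations in which each equation has finitely many unknowns.

(B) On a proper rigid space, every $\mathcal O$-torsor has a unique reduction to constant coefficients (§4). It can therefore be exponentiated with no further choice. By (A), these reductions descend from probes to spectral varieties of the first kind.

(C) Compatibility with pullback gives a comparison map for direct images. A toric computation shows that it is an isomorphism (§5).

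## 3. A compatible system of Hodge–Tate torsors

An affinoid $U$ is *toric* if it is equipped with a map to the affinoid torus $\mathbb T^d$ that is a composition of rational embeddings and finite étale maps. Let $T_1,\dots,T_d$ be the coordinates, and put $\partial_i=T_i\,\partial/\partial T_i$. Extracting $p$-power roots of the $T_i$ gives a tower $U_\infty=\varprojlim U_n$ with group $\Gamma=\bigoplus\mathbb Z_p\gamma_i$. Let $\mathcal T^\square$ be the pushout of the $\Gamma$-torsor $U_\infty$ along

$$\Gamma\to\nu^*T_U,\qquad \gamma_i\mapsto\partial_i .$$

For smooth $X$ there is a functorial isomorphism $R^1\nu_*\widehat{\mathcal O}\cong\Omega_X$, which sends the Kummer class of a unit $t$ to $d\log t$ [S2, Proposition 3.23 and Lemma 3.24]. Hence a $\nu^*T_X$-torsor has a class in $H^0(X,\Omega_X\otimes T_X)$. The class of $\mathcal T^\square$ is the identity.

**Definition 3.1.** A *Hodge–Tate torsor* on $X$ is a $\nu^*T_X$-torsor $\mathcal T_X$ whose class is the identity. For $f:X\to Y$, an *$f$-map* is a map $\mathcal T_X\to f^*\mathcal T_Y$ that is equivariant for $df:T_X\to f^*T_Y$.

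The Leray sequence for $\nu$ has two consequences. First, two Hodge–Tate torsors differ by a class in $H^1(X,T_X)$. Second, $f$-maps exist over every affinoid open of $X$, since they form a $\nu^*f^*T_Y$-torsor of class $df-df=0$.

**Proposition 3.2.** *There are Hodge–Tate torsors $\mathcal T_X$ on all smooth proper rigid spaces, and $f$-maps $\varphi_f$ for all morphisms between them, such that*

$$\varphi_{gf}=f^*\varphi_g\circ\varphi_f. \tag{2}$$

By a *finite diagram* we mean finitely many smooth proper spaces, finitely many morphisms between them, and finitely many triples $(f,g,gf)$ among these morphisms. Endomorphisms are allowed.

**Lemma 3.3.** *Let $k$ be the residue field of $C$. Fix a map $W(k)\to\mathcal O_C$ lifting the identity of $k$, and put $K=W(k)[1/p]$. Every finite diagram is the fibre, at a point $s:\operatorname{Spa}C\to M$, of a diagram of smooth proper families over a smooth rigid $K$-space $M$.*

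*Proof.* An endomorphism need not extend to any formal model, so we first subdivide. Regard the objects, morphisms and triples as simplices of dimension $0$, $1$ and $2$. Let $I$ be the finite category whose objects are these simplices and whose arrows are the face maps. Sending a simplex to its first vertex defines a diagram $X_\bullet$ indexed by $I$.

Call an arrow *marked* if it keeps the first vertex. Marked arrows are identities in $X_\bullet$. Conversely, an $I$-diagram whose marked arrows are isomorphisms gives a diagram of the original shape.

By induction on the dimension of the simplices, choose flat proper formal models $\mathfrak X_\sigma$ to which all arrows extend. The resulting diagram $\mathfrak X_\bullet$ commutes, by flatness and separatedness.

We now follow [BMS, Proposition 13.15]. Consider flat deformations of the diagram $\mathfrak X_\bullet\otimes k$ over Artinian local $W(k)$-algebras with residue field $k$. They satisfy the Rim–Schlessinger condition, because deformations of schemes and of morphisms do. The tangent space is finite-dimensional, because $I$ is finite and the schemes are proper. So there is a versal formal deformation over a complete noetherian local ring $R$.

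By finite presentation, $\mathfrak X_\bullet$ is constant modulo some pseudo-uniformiser $\varpi$ dividing $p$. Each $\mathcal O_C/\varpi^n$ is a filtered union of Artinian local $W(k)$-algebras with residue field $k$. Finitely presented diagrams, and isomorphisms between them, descend to these subalgebras. Versality therefore applies successively to the maps $\mathcal O_C/\varpi^{n+1}\to\mathcal O_C/\varpi^n$. It gives a continuous map $R\to\mathcal O_C$ along which the versal family pulls back to $\mathfrak X_\bullet$.

Replace $R$ by its image in $\mathcal O_C$, and let $M$ be the generic fibre of $\operatorname{Spf}R$. As $R$ is an excellent domain, $R[1/ph]$ is regular for some $h\neq0$. Then $M$ is smooth where $h\neq 0$ [dJ, Lemma 7.1.9], and $h(s)\ne0$ because $R\to C$ is injective.

The families over $M$ are proper and flat. At $s$ they are smooth, and the marked arrows are isomorphisms. By properness, both properties hold over a neighbourhood of $s$. ∎

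**Lemma 3.4.** *On every finite diagram there are Hodge–Tate torsors and $f$-maps satisfying (2) for the given triples.*

*Proof.* For a smooth rigid $K$-space $\mathcal X$, we have the functorial Faltings extension [S1, Corollary 6.14]

$$0\to\widehat{\mathcal O}(1)\to\mathcal E_{\mathcal X}\to\nu^*\Omega_{\mathcal X/K}\to0 .$$

Take families as in Lemma 3.3, and choose one $C$-linear section $\sigma$ of $s^*\mathcal E_M\to s^*\Omega_{M/K}$. For a member $\mathcal X\to M$ with fibre $X$, let $\mathcal E_X$ be the quotient of $\mathcal E_{\mathcal X}|_X$ by the submodule generated by the image of $\sigma$. This is an extension of $\nu^*\Omega_X$ by $\widehat{\mathcal O}$, functorial on the diagram.

Let $\mathcal T_X$ be the torsor of retractions $\mathcal E_X\to\widehat{\mathcal O}$. Composition with $f^*\mathcal E_Y\to\mathcal E_X$ defines maps $\varphi_f$ satisfying (2).

It remains to compute the class. If $t$ is a local unit on $\mathcal X$, then $t/[t^\flat]-1$ lifts $d\log t$ to $\mathcal E_{\mathcal X}$. So the boundary map sends $d\log t$ to the Kummer class of $t$, up to a universal sign. These forms generate $\Omega_X$. After changing the sign of all the actions if necessary, each $\mathcal T_X$ is a Hodge–Tate torsor. ∎

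*Proof of Proposition 3.2.* We work in a small skeleton of the category. For each $X$, fix:

- a Hodge–Tate torsor $\mathcal T^0_X$, which exists by Lemma 3.4;
- a finite affinoid cover $\mathfrak U_X$;
- a subspace $A_X\subseteq \check Z^1(\mathfrak U_X,T_X)$ mapping isomorphically onto $H^1(X,T_X)$.

Regluing $\mathcal T^0_X$ along $a_X\in A_X$ gives a torsor $\mathcal T_X^{a_X}$. Every Hodge–Tate torsor is isomorphic to one of these.

For each $f:X\to Y$, fix a finite affinoid cover $\mathfrak V_f$ refining $\mathfrak U_X$ and $f^{-1}\mathfrak U_Y$. On each member of $\mathfrak V_f$, fix an $f$-map $\mathcal T_X^0\to f^*\mathcal T_Y^0$. An $f$-map $\mathcal T^{a_X}_X\to f^*\mathcal T_Y^{a_Y}$ is then the same as a cochain $b_f\in\check C^0(\mathfrak V_f,f^*T_Y)$ with

$$\delta b_f=c_f+df(a_X)-f^*a_Y, \tag{3}$$

where $c_f$ is a fixed cocycle. The spaces $A_X$, $A_Y$ and $\ker\delta=H^0(X,f^*T_Y)$ are finite-dimensional. Hence all solutions $b_f$ of (3), for all $a_X$ and $a_Y$, lie in one finite-dimensional vector space $A_f$.

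On a common refinement of the covers, (2) is an affine-linear condition on $b_f$, $b_g$, $b_{gf}$ and the three cocycles $a$. Choose bases of all $A_X$ and $A_f$. Then (2) and (3) become a system of affine-linear equations over $C$, each in finitely many unknowns. By Lemma 3.4, every finite subsystem has a solution.

It follows that the constant $1$ is not a linear combination of the equations. So there is a linear functional on the space of polynomials of degree at most one that kills all the equations and sends $1$ to $1$. Its values on the unknowns solve the whole system. ∎

From now on we fix such a system $(\mathcal T_X,\varphi_f)$.

## 4. Twisting Higgs sheaves

### 4.1. The local correspondence

Let $X$ be smooth. Call $S\in X_{\text{proét}}$ *basic over $U$* if $U\in X_{\text{ét}}$ is toric and $S$ is pro-finite-étale over $U_\infty$. Basic objects are affinoid perfectoid and form a basis of the site.

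**Lemma 4.1.** *The functor $\nu^*$ is exact on all $\mathcal O_X$-modules. If $F$ is coherent and $S$ is basic over $U$ with $R=\widehat{\mathcal O}(S)$, then*

$$R\Gamma(S,\nu^*F)=F(U)\otimes_{\mathcal O(U)}R=F(U)\,\widehat\otimes_{\mathcal O(U)}\,R .$$

*Proof.* By Lemma A.1, $R$ is flat over $\mathcal O(U)$. Hence it is flat over the ind-finite-étale $\mathcal O(U)$-algebra $\nu^{-1}\mathcal O_X(S)$. This proves exactness. For the formula, take a finite resolution of $F|_U$ by vector bundles, and use that $\widehat{\mathcal O}$ is acyclic on $S$. ∎

Let $N$ be a coherent Higgs sheaf on a toric $U$, and let $\theta_i$ be the action of $\partial_i$. Call $N$ *small* if each $\theta_i$ has spectral radius less than $|p|^2$. In that case, let $\mathrm{LS}(N)$ be the twist of $\nu^*N$ by the $\Gamma$-torsor $U_\infty$, where $\gamma_i$ acts by $\exp\theta_i$. Passing to $U_n$ with coordinates $T_i^{1/p^n}$ multiplies $\theta_i$ by $p^n$. So every $N$ is small étale-locally.

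We need the usual cohomology computation in a relative form.

**Lemma 4.2.** *Let $S$ be basic over a toric space $W$, with ring $R$. Let $U\to W\times\mathbb T^e$ be a composition of rational embeddings and finite étale maps. Let $N$ be a finite $\mathcal O(U)$-module with commuting endomorphisms $\theta_1,\dots,\theta_e$ of spectral radius less than $|p|^2$. Let $V$ be the twist of $\nu^*N$ by the Kummer tower of $\mathbb T^e$, using the $\exp\theta_i$. Then, naturally in $N$,*

$$H^q(U\times_WS,V)\cong H^q\big(\mathrm{Kos}(\theta_1,\dots,\theta_e;N)\big)\,\widehat\otimes_{\mathcal O(W)}\,R .$$

*Proof.* The Kummer tower over $U\times_WS$ is basic over $U$. By Lemma 4.1 and the Cartan–Leray sequence, the left side is the continuous $\mathbb Z_p^e$-cohomology of

$$\widehat{\bigoplus_{\alpha\in(\mathbb Z[1/p]\cap[0,1))^e}}\ \big(N\,\widehat\otimes_{\mathcal O(W)}\,R\big)\,T^\alpha .$$

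On the summand indexed by $\alpha$, this is computed by the Koszul complex of the operators $\zeta^{\alpha_i}\exp\theta_i-1$.

Choose a norm on $N$ with all $\|\theta_i\|\le|p|^2$. If $\alpha_i\neq0$, the $i$-th operator has an inverse of norm at most $|\zeta_p-1|^{-1}$. So the completed sum over $\alpha\neq0$ is acyclic. For $\alpha=0$, the operator $\exp\theta_i-1$ is $\theta_i$ times an invertible power series in $\theta_i$. We conclude by Lemma A.1. ∎

Taking $W=\operatorname{Spa}C$ and $q=0$ gives $\nu_*\mathrm{LS}(N)=N^{\theta=0}$. In particular, $\nu_*\nu^*F=F$ for coherent $F$, and $\mathrm{LS}$ is fully faithful on small Higgs bundles.

We also use the following known result.

**Proposition 4.3** ([Fa], [H3, §6], [RC], [H2, §4]). *Let $V$ be a $v$-vector bundle on a smooth rigid space $X$. Étale-locally, $V\cong\mathrm{LS}(E)$ for a small Higgs bundle $E$. There is a canonical action of $\mathcal S_X$ on $V$ which, under any such isomorphism, is induced by the action on $E$.*

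### 4.2. Exponential lifts

Let $X$ be smooth, with a Hodge–Tate torsor $\mathcal T$. A *spectral algebra* is a coherent commutative $\mathcal O_X$-algebra $B$ with a linear map $\omega:T_X\to B$.

Let $\pi:Z\to X$ be the associated finite morphism, and put $\mathcal B=\nu^*B$. Let $\mathcal B_1^\times\subseteq\mathcal B^\times$ consist of the sections $a$ such that $a-1$ is locally topologically nilpotent. For a sheaf $F$ on $Z_v$, write $\pi_*F$ for the sheaf $S\mapsto F(Z\times_XS)$ on $X_{\text{proét}}$.

**Lemma 4.4.** *The logarithm and evaluation on $Z$ give an isomorphism*

$$\mathcal B_1^\times\xrightarrow{\ \sim\ }\mathcal B\times_{\pi_*\mathcal O}\pi_*\mathcal O_1^\times .$$

*Proof.* Let $S$ be basic. By Lemma 4.1, $A=\mathcal B(S)$ is a Banach algebra, and its diamond $\operatorname{Spd}A$ is $Z\times_XS$.

An element of the kernel has the form $1+x$, with $x$ of spectral radius $0$ and $\log(1+x)=0$. Applying $\exp$ gives $x=0$.

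For surjectivity, let $b\in A$ and $u\in\mathcal O_1^\times(\operatorname{Spd}A)$ satisfy $\log u=b$. For large $n$, the series $\exp(p^nb)$ converges in $A$ and evaluates to $u^{p^n}$. Consider the finite étale algebra

$$A'=A[y]/(y^{p^n}-\exp(p^nb)).$$

The element $u$ defines a section of $\operatorname{Spd}A'\to\operatorname{Spd}A$. Its image is open and closed in $|\operatorname{Spd}A'|=|\operatorname{Spa}A'|$ [S3, Proposition 15.4]. It therefore comes from an idempotent of $A'$ [KL1, Proposition 2.6.4].

The corresponding factor of $A'$ has rank one over $A$. We obtain $a\in A$ that evaluates to $u$ and satisfies $a^{p^n}=\exp(p^nb)$. Then $a-1$ is topologically nilpotent and $\log a=b$. ∎

Let $\omega_*\mathcal T$ be the pushout of $\mathcal T$ to a $\mathcal B$-torsor. Let $\mathcal A$ be the $\mathcal O$-torsor that it induces on $Z_v$.

**Definition 4.5.** An *exponential lift* is an $\mathcal O_1^\times$-torsor $\Lambda$ on $Z_v$ with a map $\Lambda\to\mathcal A$ that is equivariant for $\log$. Given $\Lambda$, we set

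$$\mathcal P=\omega_*\mathcal T\times_{\pi_*\mathcal A}\pi_*\Lambda,\qquad \mathrm S_\Lambda(N)=\mathcal P\times^{\mathcal B_1^\times}\nu^*N$$

for any $B$-module $N$.

**Lemma 4.6.** *The sheaf $\mathcal P$ is a $\mathcal B_1^\times$-torsor, so $\mathrm S_\Lambda$ is exact. Étale-locally on $X$, there is an isomorphism $\mathrm S_\Lambda\cong\mathrm{LS}$ of functors on coherent $B$-modules. It can be chosen simultaneously for all nilpotent thickenings of $B$.*

*Proof.* We may assume that $X=U$ is toric, that $B$ is small, and that $\mathcal T=\mathcal T^\square$. Push out the Kummer tower over $Z$ along $\gamma_i\mapsto\exp\omega(\partial_i)$. This gives an exponential lift $\Lambda^\square$.

The isomorphisms $\Lambda\cong\Lambda^\square$ over $\mathcal A$ form a $\mu_{p^\infty}$-torsor on $Z$. As $\pi$ is finite, this torsor is trivial étale-locally on $X$ [Hu, Proposition 2.6.3]. So we may assume $\Lambda=\Lambda^\square$.

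Now $\mathcal P$ has a tautological section over $U_\infty$, and Lemma 4.4 shows that $\mathcal P$ is a torsor. The cocycle of this section is $\gamma_i\mapsto\exp\omega(\partial_i)$, as required. All choices depend only on the diamond of $Z$, which is unchanged by thickening. ∎

The construction has two formal properties, both obtained by applying the evident maps to the fibre product in Definition 4.5.

**(P1)** The torsor $\mathcal P$ for $(\omega_1+\omega_2,\Lambda_1\Lambda_2)$ is the contracted product of those for $(\omega_1,\Lambda_1)$ and $(\omega_2,\Lambda_2)$.

**(P2)** Suppose we are given $f:X\to Y$, an $f$-map, a spectral algebra $(B',\omega')$ on $Y$, and an algebra map $h:f^*B'\to B$ with $\omega=h\circ f^*\omega'\circ df$. Then the $f$-map identifies $\mathcal A$ with the pullback of $\mathcal A'$. If $\Lambda$ is the pullback of $\Lambda'$, then $\mathcal P$ is induced by $\mathcal P'$.

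These identifications are compatible with each other and with composition of $f$-maps.

**Proposition 4.7.** *Suppose that $B$ is a quotient of $\mathcal S_X$. Then $\mathrm S_\Lambda$ is an equivalence from Higgs bundles that are $B$-modules to $v$-vector bundles whose canonical action factors through $B$.*

*Proof.* Consider the map

$$\mathcal Hom_{\mathcal S_X}(E,E')\to\nu_*\mathcal Hom(\mathrm S_\Lambda E,\mathrm S_\Lambda E').$$

By Lemma 4.6 it is étale-locally the corresponding map for $\mathrm{LS}$. So it is an isomorphism.

Let $V$ be in the target, and let $V'$ be its twist by $\mathcal P^{-1}$. By Proposition 4.3 and Lemma 4.6, $V'$ is étale-locally the pullback of a vector bundle on $X_{\text{ét}}$. Hence $E=\nu_*V'$ is a vector bundle with $B$-action, and $\mathrm S_\Lambda(E)=V$. ∎

### 4.3. Flat structures

On the $v$-site, let $\mathbf C=\underline{\mathbb Q_p}\otimes_{\mathbb Q_p}C$, where $\underline{\mathbb Q_p}$ is the sheaf of continuous $\mathbb Q_p$-valued functions and the tensor product is algebraic. The natural map $\mathbf C\to\mathcal O$ is injective, as one checks on points. It lifts along $\log$ to a homomorphism

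$$\mathbf C\to\mathcal O_1^\times,\qquad g\otimes c\mapsto\big(x\mapsto\mathrm{Exp}(g(x)c)\big). \tag{4}$$

A *flat structure* on an $\mathcal O$-torsor $\mathcal A$ is a global section of $\mathcal A/\mathbf C$. Equivalently, it is a $\mathbf C$-torsor contained in $\mathcal A$. Pushing it out along (4) gives an exponential lift.

**Lemma 4.8.** *On a proper rigid space $Z$, every $\mathcal O$-torsor has a unique flat structure. These flat structures are compatible with sums and pullbacks.*

*Proof.* The Primitive Comparison Theorem holds for all proper rigid spaces [S2, Theorem 3.17]. It gives

$$H^i(Z_v,\underline{\mathbb Q_p})\otimes C=H^i(Z_v,\mathcal O).$$

Since $Z$ is quasi-compact and quasi-separated, the left side is $H^i(Z_v,\mathbf C)$. Surjectivity for $i=1$ gives existence. Surjectivity for $i=0$ and injectivity for $i=1$ give $H^0(Z_v,\mathcal O/\mathbf C)=0$, hence uniqueness. The compatibilities follow from uniqueness. ∎

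Now let $W\subseteq Y$ and $B$ be as in Definition 2.1, and use the torsor $\mathcal T_Y|_W$. For a probe $(P,g,\xi)$, the map $\varphi_g$ identifies the pullback of $\mathcal A$ to $P^\circ$ with $\eta_*\mathcal T_P|_{P^\circ}$. Since $P$ is proper, Lemma 4.8 equips this pullback with a flat structure $s_P$.

**Proposition 4.9.** *If $B$ is of the first kind, there is a unique flat structure on $\mathcal A$ that pulls back to $s_P$ for every probe $P$.*

*Proof.* Let $P_1$ and $P_2$ be probes. The subspace $P_1^\circ\times_ZP_2^\circ$ is defined over $W$ by $\xi_1=\xi_2$. So it is the part over $W$ of the closed analytic subset

$$\{\mathcal I^m(\xi_1-\xi_2)=0\}\subseteq P_1\times_YP_2,\qquad m\gg0 .$$

Resolve the components of this subset that meet the preimage of $W$. We obtain a probe $P_3$ mapping to $P_1$ and $P_2$, with $P_3^\circ\to P_1^\circ\times_ZP_2^\circ$ proper and surjective.

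By density, $\eta_1$ and $\eta_2$ both pull back to $\eta_3$. The maps $\varphi$ for $P_3\to P_j$ therefore identify $\eta_{3*}\mathcal T_{P_3}$ with the pullback of $\eta_{j*}\mathcal T_{P_j}$ on all of $P_3$. By Lemma 4.8, these identifications respect the flat structures. By (2), they are compatible with the identifications with $\mathcal A$ over $P_3^\circ$. Hence $s_{P_1}$ and $s_{P_2}$ agree on $P_1^\circ\times_ZP_2^\circ$.

Take for $P_1$ a probe that surjects onto $Z$. The case $P_2=P_1$ shows that $s_{P_1}$ descends uniquely to $Z$. The case of general $P_2$ gives the asserted property. ∎

**Definition 4.10.** Let $N$ be a module over an algebra $B$ of the first kind on $W$. We set $\mathrm S_W(N)=\mathrm S_\Lambda(N)$, where $\Lambda$ is the exponential lift given by Proposition 4.9.

This is independent of $B$. Indeed, if $\mathcal S_W/\mathfrak a$ and $\mathcal S_W/\mathfrak a'$ are of the first kind, so is $\mathcal S_W/(\mathfrak a\cap\mathfrak a')$. Its flat structure restricts to the two given ones, so (P2) provides transitive identifications.

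## 5. Cohomology in smooth proper families

In this section we prove part 4 of Theorem 2.3. We write $f:X_W\to W$ for the restricted morphism and $\mathcal S$ for $\mathcal S_{X_W}$. Fix an ideal $\mathfrak a$ killing $N$ such that $B=\mathcal S/\mathfrak a$ is of the first kind. Put

$$\mathfrak b=\ker\big(\mathcal S_W\to f_*(B/JB)\big).$$

The algebra $\mathcal S_W/\mathfrak b$ is coherent by Kiehl's theorem. Let $Z$, $Z'$ and $Z''$ be the spaces attached to $B$, $B/JB$ and $\mathcal S_W/\mathfrak b$. Then $Z'$ is closed in $Z$, and $Z'\to Z''$ is proper and surjective.

### 5.1. The comparison map

**Lemma 5.1.** *The algebra $\mathcal S_W/\mathfrak b$ is of the first kind. Under $\varphi_f$, the flat structures on $Z$ and $Z''$ have the same pullback to $Z'$.*

*Proof.* Let $(P,g,\xi)$ be a probe that surjects onto $Z$. The preimage of $Z'$ in $P^\circ$ is the locus where $\xi$ lies in the image of $f^*\Omega_Y$. It is defined by $\xi\wedge f^*(\det\Omega_Y)=0$. Since $\xi$ is meromorphic, this locus is the trace on $P^\circ$ of a closed analytic subset of $P$. Let $P'$ resolve the components of that subset which meet $P^\circ$.

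On $P'^\circ$ we have $\xi=f^*\xi'$ for a unique $\xi'$, which is meromorphic by Cramer's rule. The sections $\xi$ and $\xi'$ induce the same holomorphic form on $P'$. So $P'$ is a probe both for $B$ and for $\mathcal S_W/\mathfrak b$, and $P'^\circ$ surjects onto $Z'$ and $Z''$. By (2), both flat structures pull back to $s_{P'}$. ∎

The ideal $\mathfrak b$ kills each $\mathcal Ext^q_{\mathcal S}(\mathcal S/J,N)$. Hence a power of $\mathfrak b$ kills $H^i_f(N)$, which is therefore of the first kind.

Let $\mathcal M$ be the Grothendieck abelian category of all $\mathcal S$-modules $M$ with $M=\varinjlim_m M[\mathfrak a^m]$. Extend $\mathrm S_{X_W}$ to $\mathcal M$ by taking the colimit, and call the result $\mathrm S$. The torsors $\mathcal P$ for the algebras $B_m=\mathcal S/\mathfrak a^m$ have compatible local sections, by the proof of Lemma 4.6. So $\mathrm S$ is locally isomorphic to $\nu^*$, and is exact. In the same way, $\mathrm S_W$ extends to an exact functor on $\mathfrak b$-power torsion modules.

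Write $M^J=\mathcal Hom_{\mathcal S}(\mathcal S/J,M)$.

**Lemma 5.2.** *Let $I$ be injective in $\mathcal M$. Then $\mathcal Ext^q_{\mathcal S}(\mathcal S/J,I)=0$ for $q>0$, and $I^J$ is acyclic on quasi-compact quasi-separated objects.*

*Proof.* Embed $I$ in an injective $\mathcal O$-module $Q$. Then $I$ embeds in $\varinjlim_m\mathcal Hom_{\mathcal O}(B_m,Q)$, and so it is a direct summand of this module. The Koszul resolution gives

$$\mathcal Ext^q_{\mathcal S}\big(\mathcal S/J,\mathcal Hom_{\mathcal O}(B_m,Q)\big)=\mathcal Hom_{\mathcal O}\big(\mathcal Tor_q^{\mathcal S}(\mathcal S/J,B_m),Q\big).$$

For $q>0$, the system of $\mathcal Tor$ sheaves is locally pro-zero by the Artin–Rees lemma. This proves the first claim. For $q=0$ we get a filtered colimit of sheaves $\mathcal Hom_{\mathcal O}(-,Q)$, and such sheaves are acyclic. ∎

Choose an injective resolution $N\to I^\bullet$ in $\mathcal M$. By Lemma 5.2, the complex $(I^\bullet)^J$ represents $R\mathcal Hom_{\mathcal S}(\mathcal S/J,N)$, and $f_*(I^\bullet)^J$ has cohomology sheaves $H^i_f(N)$.

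By Lemma 5.1 and (P2), the torsor used to twist $(I^\bullet)^J$ is pulled back from $W$. We thus obtain a natural map

$$\psi:\mathrm S_W\big(f_*(I^\bullet)^J\big)\to f_{\text{proét}*}\mathrm S(I^\bullet)\to Rf_{\text{proét}*}\mathrm S(N).$$

### 5.2. The comparison map is an isomorphism

Let $S\in W_{\text{proét}}$ be basic over a toric $W'$, with ring $R$. Assume that the torsors for all $\mathcal S_W/\mathfrak b^m$ are compatibly trivialised on $S$. Such $S$ form a basis. Let

$$\mu:X_{\text{proét}}/X_S\to X_{W',\text{ét}}$$

be the projection, and put $\mathcal O'=\mu_*\widehat{\mathcal O}$.

**Lemma 5.3.** *The sheaf $\mathcal O'$ is flat over $\mathcal O_{X_{W'}}$. For coherent $F$ on $X_{W'}$ and affinoid $U\in X_{W',\text{ét}}$,*

$$(F\otimes\mathcal O')(U)=F(U)\,\widehat\otimes_{\mathcal O(W')}\,R,\qquad H^i(X_{W'},F\otimes\mathcal O')=H^i(X_{W'},F)\otimes_{\mathcal O(W')}R .$$

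*Proof.* By Tate acyclicity and Lemma A.1, the rule $U\mapsto F(U)\widehat\otimes R$ defines a sheaf that is acyclic on affinoids and exact in $F$. For $F=\mathcal O$ this sheaf is $\mathcal O'$, by Lemma 4.2. Finite presentations now give the first formula, and exactness gives flatness.

Take the Čech complex of $F$ for a finite affinoid cover of $X_{W'}$. It is a complex of Banach $\mathcal O(W')$-modules with finitely generated cohomology. Its differentials therefore have closed image, and Lemma A.1 gives the second formula. ∎

The trivialisation on $S$ identifies $\mathrm S(M^J)$ with $\nu^*M^J$ on $X_S$, for all $M\in\mathcal M$. This gives a map $(I^\bullet)^J\otimes\mathcal O'\to R\mu_*\mathrm S(N)$, and hence maps

$$\chi^q:\mathcal Ext^q_{\mathcal S}(\mathcal S/J,N)\otimes\mathcal O'\to R^q\mu_*\mathrm S(N).$$

**Lemma 5.4.** *The maps $\chi^q$ are isomorphisms.*

*Proof.* The construction of $\chi$ works over any $U\in X_{W',\text{ét}}$. It can be computed with any resolution in $\mathcal M$ by modules without higher $\mathcal Ext_{\mathcal S}(\mathcal S/J,-)$, so it commutes with restriction. We may therefore work over a sufficiently small affinoid $U$. There, $\chi$ is a morphism of $\delta$-functors on the abelian category of coherent $\mathfrak a$-power torsion modules.

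Choose a chart $U\to W'\times\mathbb T^e$. By Lemma 4.6, after extracting roots of the coordinates and shrinking, $\mathrm S\cong\mathrm{LS}$ on this category. Over $U\times_{W'}S$, the Kummer tower of the base coordinates is trivial. So only the tower of $\mathbb T^e$ contributes to the twist. Lemma 4.2 then gives isomorphisms of functors

$$R^q\mu_*\mathrm S(-)\cong\mathcal Ext^q_{\mathcal S}(\mathcal S/J,-)\otimes\mathcal O'. \tag{5}$$

We do not need to compare (5) with $\chi^q$. For $q=0$, it shows that $\mu_*\mathrm S(N^J)\to\mu_*\mathrm S(N)$ is an isomorphism. Lemma 4.2 with $\theta=0$ shows that $\mu_*\nu^*N^J=N^J\otimes\mathcal O'$. Hence $\chi^0$ is an isomorphism.

Next, both $\delta$-functors are effaceable. Over the noetherian ring $\mathcal S(U)$, the injective hull of $N(U)$ is $\mathfrak a$-power torsion. It is thus a union of submodules that are finite over $\mathcal O(U)$. For $q>0$, the finitely generated module $\operatorname{Ext}^q(\mathcal S(U)/J,N(U))$ maps to zero in the corresponding group of one of these submodules. This effaces the source of $\chi^q$. By (5), it also effaces the target.

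Effaceable $\delta$-functors are universal. So a morphism between two of them is an isomorphism as soon as it is one in degree $0$. ∎

**Proposition 5.5.** *The map $\psi$ is a quasi-isomorphism.*

*Proof.* On $S$, it is induced by the composition

$$R\otimes_{\mathcal O(W')}\Gamma\big(X_{W'},(I^\bullet)^J\big)\to R\Gamma\big(X_{W'},(I^\bullet)^J\otimes\mathcal O'\big)\to R\Gamma(X_S,\mathrm S(N)).$$

The complex $(I^\bullet)^J$ has bounded coherent cohomology. So the first map is a quasi-isomorphism, by Lemmas 5.2 and 5.3. The second is one by Lemma 5.4. Using Lemma 4.1, we obtain isomorphisms

$$\mathrm S_W(H_f^i(N))(S)\cong H^i(X_S,\mathrm S(N)).$$

They are compatible with refining $S$ and $W'$, and their sheafification is the map induced by $\psi$. ∎

## 6. Proof of Main Theorem

We need one more lemma, for the singular case.

**Lemma 6.1.** *For proper $X$, we have $\mathrm{Vect}(X_v)=\varprojlim_{Y\to X}\mathrm{Vect}(Y_v)$, where $Y$ ranges over smooth proper spaces.*

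*Proof.* Every proper rigid space has a $v$-cover by a smooth proper one. So equalities of morphisms of $v$-vector bundles can be tested on smooth proper spaces.

Choose such covers $Y_0\to X$ and $Y_1\to Y_0\times_XY_0$. A compatible family $(V_Y)$ gives an isomorphism between the two pullbacks of $V_{Y_0}$ to $Y_1$. Testing on smooth proper spaces shows that this isomorphism descends to $Y_0\times_XY_0$ and satisfies the cocycle condition. So $V_{Y_0}$ descends to a bundle $V$ on $X$.

For any $Y\to X$, the bundles $V|_Y$ and $V_Y$ are identified on a smooth proper cover of $Y\times_XY_0$. The same test shows that this identification descends to $Y$, compatibly in $Y$. Morphisms descend in the same way. ∎

*Proof of Theorem 2.3.* The functors are those of Definition 4.10. They are exact by Lemma 4.6. They are faithful because they are twists of $\nu^*$, and $\nu_*\nu^*F=F$ for coherent $F$. They are compatible with restriction from $Y$ to $W$, as one sees by using a resolution of the proper spectral variety as a probe.

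Suppose $W=Y$. Every spectral algebra on $Y$ has a proper space $Z$, hence a unique flat structure by Lemma 4.8. If such an algebra $B$ acts on $N$ and induces its Higgs field, apply (P2) to the inclusion of the image of $\mathcal S_Y$ in $B$. This shows that $\mathrm S_Y(N)$ can be computed using $B$, even if $B$ is not a quotient of $\mathcal S_Y$.

1. If $B_j$ acts on $N_j$, then $B_1\otimes B_2$ acts on $N_1\otimes N_2$, with $\omega=\omega_1+\omega_2$. Lemma 4.8, (P1) and (P2) give the tensor structure. Its coherence follows from the uniqueness of flat structures. Any finite collection of Higgs bundles or $v$-vector bundles is acted on by one coherent quotient of $\mathcal S_Y$; for the latter, use Proposition 4.3. So Proposition 4.7 gives the equivalence. Its inverse is exact because $\mathrm S_Y$ is exact and faithful on coherent Higgs sheaves.

2. Apply (P2) to $\varphi_f$ and $B=f^*B'$. The flat structures match by Lemma 4.8. Compatibility with composition is equation (2).

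3. Take the limit of the equivalences $\mathrm S_Y$ over all smooth proper $Y\to X$, which is possible by part 2. Then apply Lemma 6.1.

4. This is Lemma 5.1 and Proposition 5.5. ∎

Theorems 1.1 and 1.3 are special cases.

*Proof of Corollary 1.2.* For part 1, take the 2-limit of Theorem 1.1 over the diagram. For part 2, restrict to rank one. This gives a natural group isomorphism

$$\operatorname{Pic}(X)\times H^0(X,\Omega_X)\cong\operatorname{Pic}_v(X),$$

which is $\nu^*$ on the first factor. By Lemma 4.6, the bundle attached to $(L,\theta)$ is étale-locally given by the cocycle $\gamma_i\mapsto\exp\theta(\partial_i)$. Its Hodge–Tate logarithm is therefore $\theta$. ∎

*Proof of Corollary 1.4.* Over $W$, the relative Primitive Comparison Theorem gives

$$(R^if_*\mathbb L)\otimes\widehat{\mathcal O}=R^if_{\text{proét}*}(\mathbb L\otimes\widehat{\mathcal O});$$

see [S1, Corollary 5.11] and [SW, Theorem 10.5.1]. Now apply Theorem 1.3. ∎

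## Appendix A. A lemma on completed tensor products

**Lemma A.1.** *Let $S$ be basic over a toric $U$, with ring $R$. The functor $-\widehat\otimes_{\mathcal O(U)}R$ preserves short exact sequences of Banach $\mathcal O(U)$-modules. On finite modules it agrees with $-\otimes_{\mathcal O(U)}R$. In particular, $R$ is flat over $\mathcal O(U)$.*

*Proof.* Put $A=\mathcal O^+(U)$ and $A_\infty=\widehat{\mathcal O}^+(U_\infty)$. Up to bounded $p$-torsion, $A_\infty$ is the completed free $A$-module on the fractional monomials [S1, Lemma 6.18 and its proof]. By almost purity, $R^+/p^n$ is almost flat over $A_\infty/p^n$. Hence there is $c$ such that $p^c$ kills

$$\operatorname{Tor}^{A/p^n}_i(R^+/p^n,-)\qquad\text{for all } n \text{ and all } i>0 .$$

By the open mapping theorem, a short exact sequence of Banach modules has a short exact sequence of open bounded $A$-lattices. These are $p$-torsionfree, so the sequence stays exact modulo $p^n$. After tensoring with $R^+/p^n$, it is exact up to a kernel killed by $p^c$. Passing to the limit and inverting $p$ proves exactness.

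The assertion on finite modules follows by taking a finite presentation. ∎

## References

- [AG] A. Abbes, M. Gros, *The $p$-adic Simpson correspondence II: functoriality by proper direct image and Hodge–Tate local systems – an overview*, arXiv:2210.10536.
- [AGT1] A. Abbes, M. Gros, T. Tsuji, *The $p$-adic Simpson correspondence*, Ann. of Math. Studies 193, 2016.
- [AGT2] A. Abbes, M. Gros, T. Tsuji, *Twisting Higgs modules and functorial aspects of the $p$-adic Simpson correspondence*, arXiv:2605.02664.
- [Bh] B. Bhatt, *Non-abelian $p$-adic Hodge theory and stacks*, arXiv:2611.13877.
- [BMS] B. Bhatt, M. Morrow, P. Scholze, *Integral $p$-adic Hodge theory*, Publ. Math. IHÉS 128 (2018).
- [CL] H. Cai, Z. Liu, *A $p$-adic Simpson correspondence for singular rigid-analytic varieties*, arXiv:2512.21418.
- [dJ] A. J. de Jong, *Crystalline Dieudonné module theory via formal and rigid geometry*, Publ. Math. IHÉS 82 (1995).
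- [Fa] G. Faltings, *A $p$-adic Simpson correspondence*, Adv. Math. 198 (2005).
- [Ge] L. Gerth, *A Hodge–Tate decomposition with rigid analytic coefficients*, arXiv:2411.07366.
- [Gu] H. Guo, *Hodge–Tate decomposition for non-smooth spaces*, J. Eur. Math. Soc. 25 (2023).
- [H1] B. Heuer, *Diamantine Picard functors of rigid spaces*, arXiv:2103.16557.
- [H2] B. Heuer, *A $p$-adic Simpson correspondence for smooth proper rigid varieties*, Invent. Math. 240 (2025).
- [H3] B. Heuer, *Moduli spaces in $p$-adic non-abelian Hodge theory*, arXiv:2207.13819.
- [Hu] R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, Vieweg, 1996.
- [KL1] K. Kedlaya, R. Liu, *Relative $p$-adic Hodge theory: foundations*, Astérisque 371 (2015).
- [KL2] K. Kedlaya, R. Liu, *Relative $p$-adic Hodge theory, II: imperfect period rings*, arXiv:1602.06899.
- [RC] J. E. Rodríguez Camargo, *Geometric Sen theory over rigid spaces*, arXiv:2205.02016.
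- [S1] P. Scholze, *$p$-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013), with corrigendum.
- [S2] P. Scholze, *Perfectoid spaces: a survey*, Current Developments in Mathematics 2012.
- [S3] P. Scholze, *Étale cohomology of diamonds*, arXiv:1709.07343.
- [SW] P. Scholze, J. Weinstein, *Berkeley lectures on $p$-adic geometry*, Ann. of Math. Studies 207, 2020.
- [Te] M. Temkin, *Functorial desingularization of quasi-excellent schemes in characteristic zero: the non-embedded case*, Duke Math. J. 161 (2012).
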